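# A summability theorem for defects, yielding the Berry–Esseen theorem for quasimorphisms and for random walks on hyperbolic and Teichmüller spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Berry–Esseen theorem, with rate $n^{-1/2}$ under a third moment assumption, for an arbitrary quasimorphism evaluated along a random walk. We do the same for the displacement of non-elementary random walks on Gromov hyperbolic spaces, Teichmüller spaces and rank one CAT(0) spaces.

The proof bounds the Kantorovich distance first, and then passes to the Kolmogorov distance without loss by a convolution inequality of Mattner (2022).

The main technical result is that a function of independent letters which is additive up to a bounded error has long range interactions that are summable over dyadic scales, and not merely square summable.

## 1. Introduction, from central limit theorems on groups to Theorem 1.2

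### 1.1. Aim

This paper proves Theorem 1.2, a Berry–Esseen bound for functions of i.i.d. sequences that are only approximately additive. No smoothness or decay of dependence is assumed of these functions. Corollary 1.3 and Theorem 1.5 are the applications named in the title.

We follow the plan of Mattner (2022) for independent sums: obtain the right order in the Kantorovich distance, cut the sum into two halves, and apply his convolution inequality, recalled as Theorem 3.4. That inequality asks nothing of the halves beyond independence and Kantorovich closeness to laws with bounded densities. This matters here, since neither half is a sum of independent variables. The Kantorovich bound rests on the summability Theorem 3.2.

### 1.2. Some notation and conventions

Let $(X_i)_{i\in\mathbb Z}$ be i.i.d. *letters* in a measurable space, realised as coordinates, and let $\tau$ be the shift. Intervals such as $]a,b]$ are intervals of integers. We write $\mathbb E_I$ for conditional expectation given $(X_i)_{i\in I}$, so that $\mathbb E_I\mathbb E_J=\mathbb E_{I\cap J}$. *Dyadic* means belonging to $\{1,2,4,\dots\}$. Outside section 2, constants implied by $\ll$ and $O$ in proofs are absolute unless indicated.

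Let $\mathrm N_s$ be the centred normal law with standard deviation $s$. For a bounded signed measure $\nu$ on $\mathbb R$ of mass zero, with distribution function $F_\nu$, put
$$\|\nu\|_{\mathrm K}:=\|F_\nu\|_\infty,\qquad \zeta_1(\nu):=\|F_\nu\|_1 .$$
If also $\int|x|^3\,\mathrm d|\nu|<\infty$ and the first two moments vanish, let $\zeta_3(\nu)$ be the supremum of $|\int\varphi\,\mathrm d\nu|$ over $\varphi$ with $\varphi''$ 1-Lipschitz. We use the standard facts, see Mattner (2022, sections 1 and 5),
$$\zeta_1(\mathcal L(U)-\mathcal L(V))\le\mathbb E|U-V|,\qquad \zeta_r(\nu*\nu')\le\zeta_r(\nu)\|\nu'\|_{\mathrm{TV}},\qquad \zeta_1(\nu*\mathrm N_s)\le\frac{\zeta_3(\nu)}{s^2}. \tag{1}$$

In a metric space, $(x,y)_w:=\frac12(d(w,x)+d(w,y)-d(x,y))$ is the Gromov product.

### 1.3. The central limit theorems, and Problem 1.1

Let the letters lie in a group, and put $Z_n:=X_1\cdots X_n$. Under a second moment assumption, a central limit theorem is known for each of the following.

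**(a)** $f(Z_n)$, where $f$ is a *quasimorphism*, that is, a real function whose *defect* $\sup_{g,h}|f(gh)-f(g)-f(h)|$ is finite. This is due to Björklund and Hartnick (2011).

**(b)** $d(o,Z_no)$, for a non-elementary random walk by isometries of a hyperbolic space, a Teichmüller space, or another space with contracting isometries. See Benoist and Quint (2016), Horbez (2018), Mathieu and Sisto (2020), and Choi (2022, 2023).

**Problem 1.1.** Given a finite third moment and a nondegenerate limit, is the Kolmogorov error in (a) and (b) of order $n^{-1/2}$?

### 1.4. Known partial solutions

For general hyperbolic spaces and for Teichmüller spaces, the best rate known to us is $n^{-1/5}$, due to Choi (2023). For general quasimorphisms we know of no published rate.

The rate $n^{-1/2}$ has been obtained when the increments depend only weakly on distant letters. This covers the spectral method of Le Page (1982) for matrix products, and the counting results of Cantrell (2021) for Hölder-type functions on hyperbolic groups. For matrix products under low moments, see Cai, Shao, Xiao and Zhang (2026).

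Closest in method is Jirak (2026), who also passes from $\zeta_1$ to $\|\cdot\|_{\mathrm K}$ by Mattner's inequality and a concentration estimate. He treats stationary sums with $\sum_r r^{1/2}\theta_r<\infty$, where $\theta_r$ is the influence on one summand of the letter at lag $r$.

A bounded defect does not imply such a condition. For independent symmetric signs, consider
$$\sum_{i=1}^nX_i+\sum_{j\ge1}j^{-2}2^{-j}\sum_{i=1}^{n-2^j}X_iX_{i+1}\cdots X_{i+2^j}.$$
This is additive under concatenation up to an error of $2$, while its stationary summand has $\theta_r\asymp1/(r\log^2r)$.

### 1.5. A solution, Theorem 1.2, to Problem 1.1

Given measurable real functions $f_n$ of $n$ letters, with $f_0=0$, put
$$Q(a,b):=f_{b-a}(X_{a+1},\dots,X_b),\qquad Q_n:=Q(0,n).$$
Our hypothesis is that there are a function $\Theta$ of $(X_i)_{i\in\mathbb Z}$ and a number $D<\infty$ with
$$|Q(a,b)-Q(a,0)-Q(0,b)|\le\Theta\quad\text{a.s., for all }a\le0\le b, \tag{2}$$
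$$\|\Theta\|_3\le D,\qquad \|\Theta-\mathbb E_{]-m,m]}\Theta\|_3\le D/m\quad\text{for }m\ge1. \tag{3}$$
Only the majorant $\Theta$ has to be approximately local. The defects may depend on distant letters in any way.

**Theorem 1.2** (Berry–Esseen for almost additive functions). *Assume (2), (3) and $\Gamma:=\|Q_1-\mathbb EQ_1\|_3+D<\infty$. Then $\lambda:=\lim\mathbb EQ_n/n$ and $\sigma^2:=\lim\operatorname{Var}(Q_n)/n$ exist. If $\sigma>0$, then, with an absolute constant $c$,*
$$\Big\|\mathcal L\Big(\frac{Q_n-n\lambda}{\sigma\sqrt n}\Big)-\mathrm N_1\Big\|_{\mathrm K}\le\frac{c\,\Gamma^3}{\sigma^3\sqrt n}\qquad\text{for }n\ge1. \tag{4}$$

This is proved in section 3. Taking $\Theta$ constant solves part (a) of Problem 1.1.

**Corollary 1.3.** *Let $f$ be a measurable quasimorphism of defect $D$ on a measurable group or semigroup, with $\mathbb E|f(X_1)|^3<\infty$. Then $Q_n:=f(Z_n)$ satisfies (4) whenever $\sigma>0$.*

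For part (b), consider any metric space with a base point $o$.

**Definition 1.4.** A pair $(p,q)$ of points is *$\delta$-thin* if every quadruple made of $p$, $q$ and two arbitrary points, labelled $w,x,y,z$ in any order, satisfies
$$(x,z)_w\ge\min\{(x,y)_w,(y,z)_w\}-\delta. \tag{5}$$
A countably supported law $\mu$ on the isometry group is *non-elementary* if the semigroup generated by its support contains $g,h$ such that:

1. $d(o,g^no)\to\infty$ and $d(o,h^no)\to\infty$;
2. for some $\delta$, all pairs $(o,g^no)$ and $(o,h^no)$ are $\delta$-thin;
3. $\sup_{m,n\ge1}(u^mo,v^no)_o<\infty$ for any two different entries $u,v$ of $(g,g^{-1},h,h^{-1})$.

**Theorem 1.5.** *Let the letters have a non-elementary law, with $\mathbb E\,d(o,X_1o)^3<\infty$. Then $Q_n:=d(o,Z_no)$ satisfies the assumptions of Theorem 1.2. Hence, if $\sigma>0$, its Kolmogorov error is $O(n^{-1/2})$.*

This is proved in section 2. For criteria for $\sigma>0$, see Choi (2023).

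**Examples 1.6.** (a) In a Gromov hyperbolic space, proper or not, all pairs are $\delta$-thin for one $\delta$. So conditions 1–3 hold for any two loxodromics with disjoint fixed point sets.

(b) Let $g,h$ translate along geodesic lines that have bounded projections onto each other and are strongly contracting. We use the latter property in the standard form that, for some $\kappa$, the nearest point projection $\pi$ satisfies
$$d(x,y)\ge d(x,\pi x)+d(\pi x,\pi y)+d(\pi y,y)-\kappa\quad\text{ if }d(\pi x,\pi y)>\kappa.$$
Then $d(x,p)=d(x,\pi x)+d(\pi x,p)+O(\kappa)$ for $p$ on the line, which gives condition 3. Condition 1 is clear.

For $p,q$ on the line, the distances among $p,q,x,y$ agree up to $O(\kappa)$ with those in a tree. Namely, attach segments to the line at $\pi x$ and $\pi y$ if $d(\pi x,\pi y)>\kappa$, and otherwise attach the tripod spanned by $x,y,\pi x$. This gives condition 2.

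Thus Theorem 1.5 covers independent pseudo-Anosov classes acting on Teichmüller space with the Teichmüller metric, by Minsky (1996). It also covers independent rank one isometries of a proper CAT(0) space, by Bestvina and Fujiwara (2009).

The order $n^{-1/2}$ is exact whenever $Q_n$ is integer valued, as for word metrics. The next example shows that moment bounds on the defects cannot replace (2) and (3).

**Example 1.7.** Let $W_n$ be the sum of $n$ standard normal letters, and let $Q_n:=W_n\mathbf 1\{|W_n|>\frac14\log n\}$. Then $\sup_n\mathbb E\,e^{|Q_n-W_n|}<\infty$, so the defects have uniformly exponential tails. But $\mathbb P(Q_n=0)\asymp n^{-1/2}\log n$.

## 2. Theorem 1.2 applied to random walks on metric spaces

This section proves Theorem 1.5 and is not needed later. The use of Schottky sets and aligned chains is taken from Gouëzel (2022) and Choi (2022). We replace their pivotal times by a deletion procedure whose failure is a local event.

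Two applications of (5) give, for a quadruple containing a $\delta$-thin pair,
$$(x,y)_w>(y,z)_w+\delta\quad\Longrightarrow\quad|(x,z)_w-(y,z)_w|\le\delta. \tag{6}$$
Given $C\ge0$ and a pair $\gamma=(p,q)$, of *length* $d(p,q)$, write $x\prec\gamma$ if $(x,q)_p\le C$, and $\gamma\prec y$ if $(p,y)_q\le C$. For $\gamma'=(p',q')$, write $\gamma\prec\gamma'$ if all four of $p\prec\gamma'$, $q\prec\gamma'$, $\gamma\prec p'$, $\gamma\prec q'$ hold.

**Lemma 2.1.** *Let $x\prec\gamma_1\prec\dots\prec\gamma_r\prec y$, where the $\gamma_i=(p_i,q_i)$ are $\delta$-thin and longer than $2C+5\delta$. Then $(x,y)_{p_i}\le C+3\delta$ for every $i$.*

*Proof.* We show inductively that $(x,q_i)_{p_i}\le C+2\delta$. This holds for $i=1$. If it holds for $i$, then $(x,p_i)_{q_i}>C+3\delta$, while $(p_i,z)_{q_i}\le C$ for $z\in\{p_{i+1},q_{i+1}\}$. By (6), for both these $z$, the difference $d(x,z)-d(p_i,z)$ is within $2\delta$ of $d(x,q_i)-d(p_i,q_i)$. Hence
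$$(x,q_{i+1})_{p_{i+1}}\le(p_i,q_{i+1})_{p_{i+1}}+2\delta\le C+2\delta .$$
By symmetry $(p_i,y)_{q_i}\le C+2\delta$, so $(y,q_i)_{p_i}>C+3\delta$. Now apply (6) with $w=p_i$. ∎

**Lemma 2.2.** *For non-elementary $\mu$ there are $L,C,\delta$ and a set $\mathcal S\subseteq(\operatorname{supp}\mu)^L$ of 256 words whose products $s$ have the following properties. Each pair $(o,so)$ is $\delta$-thin and longer than $2C+5\delta$. For each point $x$, at most one word has $(x,so)_o>C$, and at most one has $(x,s^{-1}o)_o>C$.*

*Proof.* Let $\delta_0$ and $C_0$ be the bounds in conditions 2 and 3. Passing to powers, we may assume that $g$ and $h$ are products of equally many elements of $\operatorname{supp}\mu$, and that all their positive powers move $o$ by more than $2C_0+5\delta_0$.

For the 256 positive words $w$ of length 8 in $g,h$, put $s_w:=wg^lw$. Below, $O(1)$ means bounded as $l\to\infty$. The pair $(o,s_wo)$ is within $O(1)$ of $(wo,wg^lo)$. So it is $\delta$-thin with $\delta$ independent of $l$, and has length $d(o,g^lo)+O(1)$.

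For $w\ne w'$, cancel the common prefix of $w,w'$ in $g^{-l}w^{-1}w'g^l$. The result is a reduced word. Its factors, namely $g^{-l}$, at most 16 single letters, and $g^l$, give a chain as in Lemma 2.1 with constants $C_0,\delta_0$. Hence $d(s_wo,s_{w'}o)\ge2d(o,g^lo)-O(1)$. That is, $(s_wo,s_{w'}o)_o\le C_1$ with $C_1$ independent of $l$. The same holds for the inverses, by cancelling the common suffix in $g^lw{w'}^{-1}g^{-l}$.

By (5), the last claim holds with $C:=C_1+\delta$. Finally fix $l$ large. ∎

*Proof of Theorem 1.5.* 1. Put $Z_{-n}:=(X_{-n+1}\cdots X_0)^{-1}$ and $z_n:=Z_no$, with $z_0=o$. Then $Q(a,b)=d(z_a,z_b)$, and the left side of (2) equals $2(z_a,z_b)_o$.

Cut $\mathbb Z$ into blocks $]tL,(t+1)L]$. Choose $\varepsilon>0$ such that $\mu^{\otimes L}$ dominates $\varepsilon$ times the uniform law on $\mathcal S$. On an enlarged probability space, *mark* some blocks, in such a way that blocks with their marks are i.i.d., each block is marked with probability $\varepsilon$, and a marked block carries a uniform word of $\mathcal S$. Identify a marked block with its pair $(z_{tL},z_{(t+1)L})$.

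For $i\le j$, list in order the marked blocks contained in $]i,j]$, and allow three moves on the current list:

- delete two neighbours $\gamma,\gamma'$ for which $\gamma\prec\gamma'$ fails;
- delete the first entry $\gamma$ if $z_i\prec\gamma$ fails;
- delete the last entry $\gamma$ if $\gamma\prec z_j$ fails.

Let $A_{ij}$ be the event that some sequence of moves empties the list.

2. Condition on the marks and on all letters outside the listed blocks. Let $k$ be the length of the list.

An emptying sequence gives each entry one of four labels: left or right member of a deleted couple, deleted as first, or deleted as last. The couples do not cross, so the labels determine which relations have to fail. For each possible labelling, fix one compatible order of moves.

By isometry invariance, the failure required at a move depends only on the words deleted at that move or earlier. It requires one of at most four inequalities $(x,s^{\pm1}o)_o>C$, where $s$ is being deleted and $x$ does not depend on $s$. Given the words deleted earlier, it therefore has probability at most $4/256$. There are at least $k/2$ moves. So $A_{ij}$ has conditional probability at most $4^k\,64^{-k/2}=2^{-k}$.

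Letters in marked blocks have bounded displacement. Also, $]i,j]$ contains at least $(j-i)/L-3$ blocks not containing a given time $t$. With constants depending on $\mu$ and $o$, it follows that
$$\mathbb E\big[\mathbf 1_{A_{ij}}d(o,X_to)^3\big]\ll\mathbb E\big[2^{-k}(1+d(o,X_to)^3)\big]\ll(1-\varepsilon/2)^{(j-i)/L}.$$
By the triangle inequality, there is $\kappa>0$ with
$$\|\mathbf 1_{A_{ij}}d(o,z_j)\|_3\ll e^{-\kappa(j-i)}\qquad\text{for }i\le0\le j. \tag{7}$$

3. Given $a\le0\le b$, apply moves to the list of $]a,b]$ until none is possible. The survivors, if any, form a chain from $z_a$ to $z_b$. Let $i$ be the right endpoint of the last survivor in $]a,0]$, or $a$ if there is none. Let $j$ be the left endpoint of the first survivor in $]0,b]$, or $b$ if there is none.

No move reaches across a survivor, so $A_{ij}$ occurs. Moreover $(z_a,z_b)_{z_j}\le C+3\delta$, by Lemma 2.1 or because $j=b$. Therefore
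$$2(z_a,z_b)_o\le2C+6\delta+2\sum_{i\le0\le j}\mathbf 1_{A_{ij}}d(o,z_j).$$
Let $\Theta$ be the conditional expectation of the right side given all letters. Then (2) holds. The $(i,j)$ term of $\Theta$ depends only on the letters in $]i,j]$, so (7) gives (3). ∎

## 3. The summability Theorem 3.2, the $\zeta_1$ Theorem 3.3, and a proof of Theorem 1.2

We state here the ingredients of the proof of Theorem 1.2, and deduce it from them. Its assumptions are in force from now on. We write $\Theta_x:=\Theta\circ\tau^x$, and likewise $\Lambda_x$ below.

The following lemma, proved in section 6, adapts the biharmonic representative of a quasimorphism used by Björklund and Hartnick (2011).

**Lemma 3.1.** *There are $u_{ij}\in L^3$ for $i\le j$, and $\Lambda\ge0$, such that, with*
$$S(I):=\sum_{i,j\in I,\ i\le j}u_{ij},\qquad S_n:=S(]0,n]),\qquad \Psi_I(x):=\sum_{i,j\in I,\ i\le x<j}u_{ij},$$
*the following hold.*

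**(a)** *$u_{i+1,j+1}=u_{ij}\circ\tau$. For every interval $I$, possibly empty or infinite, $\mathbb E_Iu_{ij}$ equals $u_{ij}$ if $i,j\in I$, and $0$ otherwise.*

**(b)** *$\|S_n-(Q_n-\mathbb EQ_n)\|_3\le4D$.*

**(c)** *$|\Psi_I(x)|\le\mathbb E_I\Lambda_x$ for $I=\,]a,b]$ and $a\le x\le b$. Further, $\|\Lambda\|_3\le4D$ and $\|\Lambda-\mathbb E_{]-m,m]}\Lambda\|_3\le3D/m$.*

By (a), the $u_{ij}$ are centred and orthogonal. Put $v_t:=\mathbb Eu_{0t}^2$, $\sigma^2:=\sum_{t\ge0}v_t$ and $s_n^2:=\mathbb ES_n^2=\sum_t(n-t)_+v_t$. Letting $I\uparrow\mathbb Z$ in (c), we get
$$\sum_ttv_t\le16D^2,\qquad n\sigma^2-16D^2\le s_n^2\le n\sigma^2,\qquad\sigma\ll\Gamma. \tag{8}$$
By (b), $\operatorname{Var}(Q_n)/n\to\sigma^2$. Since $|\mathbb EQ_{m+n}-\mathbb EQ_m-\mathbb EQ_n|\le D$, Fekete's lemma shows that $\lambda$ exists and
$$|\mathbb EQ_n-n\lambda|\le D. \tag{9}$$

We measure the interactions of range at least $n$ by
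$$\beta_n:=\Big(n\sum_{t\ge n}v_t\Big)^{1/2}.$$
From (8), $\sum_{n\text{ dyadic}}\beta_n^2\le32D^2$. Used in section 5, this would leave an extra factor $\sqrt{\log n}$ in (4). Our main technical result removes it.

**Theorem 3.2** (summability). $\displaystyle\sum_{n\text{ dyadic}}\beta_n\ll D$.

This is proved in section 4, and used in section 5 to prove:

**Theorem 3.3.** *If $\sigma=1$, then $\zeta_1(\mathcal L(Q_n-n\lambda)-\mathrm N_{\sqrt n})\ll\Gamma^3$ for $n\ge1$.*

For a single law, such a bound yields only the Kolmogorov rate $n^{-1/4}$. For a convolution there is no such loss.

**Theorem 3.4** (Mattner 2022, Theorem 3.2). *Let $P_1,P_2,R_1,R_2$ be laws on $\mathbb R$, where $R_i$ has a density bounded by $L_i$. Then*
$$\|P_1*P_2-R_1*R_2\|_{\mathrm K}\le\Big(\sqrt{L_2\,\zeta_1(P_1-R_1)}+\sqrt{L_1\,\zeta_1(P_2-R_2)}\Big)^2.$$

*Proof of Theorem 1.2 assuming Lemma 3.1 and Theorem 3.3.* 1. We may assume $\lambda=0$ and $\sigma=1$. Then $\Gamma\gg1$, so we may also assume $n\ge16$. Put $n':=\lfloor n/2\rfloor$, $n'':=\lceil n/2\rceil$, and
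$$W:=Q(-n',n''),\qquad T_m:=Q(-n',-m)+Q(m,n'')\quad\text{for }0\le m\le n/8.$$
The two summands of $T_m$ are independent, and each involves at least $n/4$ letters. Theorems 3.3 and 3.4 give
$$\|\mathcal L(T_m)-\mathrm N_{\sqrt{n-2m}}\|_{\mathrm K}\ll\frac{\Gamma^3}{\sqrt n},\qquad\text{hence}\qquad\sup_y\mathbb P(|T_m-y|\le r)\ll\frac{\Gamma^3+r}{\sqrt n}. \tag{10}$$
Since $|W-T_0|\le\Theta$, it remains to prove $\mathbb P(|W-x|\le\Theta)\ll\Gamma^3/\sqrt n$ for every $x$. For $\Theta=D$, this already follows from (10) with $m=0$.

2. Put $\Theta_y^l:=\mathbb E_{]y-l,y+l]}\Theta_y$. Let $B_2$ be the sure event. For dyadic $m\ge4$, let $B_m$ be the event that some $y\in\{0,\pm1,\pm2,\pm4,\dots,\pm m/2\}$ satisfies
$$\Theta_y^{m/2}>Dm\qquad\text{or}\qquad|\Theta_y^{m/2}-\Theta_y^{m/4}|>Dm^{-1/3}.$$
This event depends only on the letters in $]-m,m]$. By (3) and Markov's inequality, $\mathbb P(B_m)\ll m^{-2}\log m$. So there is almost surely a largest dyadic $m^*$ for which $B_{m^*}$ occurs.

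On $\{m^*=m\}$, martingale convergence gives
$$\Theta_y\le2Dm+D\sum_{j\ge3}2^{-j/3}\le4Dm\qquad\text{for }y\in\{0,\pm m\}.$$
If also $m\le n/8$ and $|W-x|\le\Theta$, then cutting at $\pm m$ yields $|T_m+Q(-m,m)-x|\le12Dm$. Now $T_m$ is independent of the letters in $]-m,m]$. So (10) gives, with sums over dyadic $m\ge2$,
$$\mathbb P(|W-x|\le\Theta)\ll\sum_{m\le n/8}\mathbb P(B_m)\frac{\Gamma^3+Dm}{\sqrt n}+\sum_{m>n/8}\mathbb P(B_m)\ll\frac{\Gamma^3}{\sqrt n}.\qquad∎$$

## 4. Proof of the summability Theorem 3.2

We maximise the defect over the position of the cut. The expected maximum is bounded, and we show that its increments control the interactions at the corresponding scales. Controlling fluctuations by increments of an expected maximum is an idea of Dekking and Host (1991), from branching random walks.

*Proof.* 1. *The maxima.* For $I=\,]c,c+4n]$ and either sign, put
$$Y_I^\pm(x):=\pm\Psi_I(x)-\mathbb E_I\Lambda_x,\qquad M_I^\pm:=\max_{c+n\le x\le c+3n}Y_I^\pm(x).$$
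By Lemma 3.1(c), $-2\,\mathbb E_I\Lambda_{c+n}\le M_I^\pm\le0$. Hence the mean $m_n^\pm$ and the standard deviation $\omega_n^\pm$ of $M_I^\pm$ are at most $8D$ in modulus. We omit the sign when either one will do.

Let $k\ge2$ be dyadic, to be fixed in step 6. Implied constants do not depend on $k$. Put
$$K:=k^2,\qquad N:=2Kn,\qquad N':=2KN,\qquad J:=\,]0,4N],$$
and split $]N,3N]$ into consecutive intervals $I_1,\dots,I_K$ of length $4n$.

2. *Upper deviations.* Every cut $x$ admitted in $M_{I_r}$ is admitted in $M_J$, and $\mathbb E_{I_r}Y_J(x)=Y_{I_r}(x)$. Hence $\mathbb E_{I_r}M_J\ge M_{I_r}$. In particular $m_N\ge m_n$, and
$$(M_{I_r}-m_N)_+\le|\mathbb E_{I_r}M_J-m_N|.$$
The variables $\mathbb E_{I_r}M_J-m_N$ are projections of $M_J-m_N$ onto $K$ mutually orthogonal subspaces. By Bessel's inequality, $\|(M_{I_1}-m_N)_+\|_2\le\omega_N/k$. Applied with $N$ in place of $n$, this gives
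$$\|(M_J-m_n)_+\|_2\le m_{N'}-m_n+\omega_{N'}/k. \tag{11}$$

3. *Averaging over the best cuts.* Let $x_r$ be the first maximiser in $M^\pm_{I_r}$. It depends only on the letters in $I_r$. The terms $u_{ij}$ of $\Psi_J(x_r)-\Psi_{I_r}(x_r)$ form three sums:

- $H_r$, with $i$ to the left of $I_r$ and $j$ to its right;
- $R_r$, with $i\in I_r$, $i\le x_r$, and $j$ to the right of $I_r$;
- $L_r$, with $i$ to the left of $I_r$, and $j\in I_r$, $j>x_r$.

The average $H:=K^{-1}\sum_rH_r$ involves no maximiser, so it is the same for both signs. Averaging the inequalities $M_J^\pm\ge Y_J^\pm(x_r)$ over $r$ gives
$$M_J^\pm-m_n^\pm\ \ge\ \pm H+\rho^\pm, \tag{12}$$
where
$$\rho^\pm:=\frac1K\sum_{r=1}^K\Big(M_{I_r}^\pm-m_n^\pm\pm R_r\pm L_r-\big[(\mathbb E_J-\mathbb E_{I_r})\Lambda_x\big]_{x=x_r}\Big).$$

4. *The remainder.* We claim that
$$\|\rho^\pm\|_2\ll\omega_n^\pm/k+k^{-1/2}(\beta_n+\beta_{kn})+Dn^{-2/3}. \tag{13}$$
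The independent variables $M_{I_r}-m_n$ contribute $\omega_n/k$.

Each admitted cut has $]x-n,x+n]\subseteq I_r$, so $\|(\mathbb E_J-\mathbb E_{I_r})\Lambda_x\|_3\le6D/n$. The maximum modulus over the $2n+1$ cuts therefore has $L^3$ norm $\ll Dn^{-2/3}$.

Write $I_r=\,]c,c+4n]$. Split $R_r=R_r'+R_r''$ according to whether $j\le c+4(k+1)n$ or not. For either range of $j$, let $T$ be the sum of the $u_{ij}$ over that range and $c<i\le c+3n$. The part of $T$ with $i\le x$ is $T-\mathbb E_{]x,\infty[}T$. By Doob's inequality, its maximum modulus over $x$ has $L^2$ norm at most $3\|T\|_2$. We have $j-i\ge n$ in the first range and $j-i\ge kn$ in the second. Thus
$$\|R_r'\|_2\ll\beta_n,\qquad\|R_r''\|_2\ll k^{-1/2}\beta_{kn}.$$
The $R_r'$ are centred, since $\mathbb E_{]-\infty,c+4n]}R_r'=0$. Also, $R_r'$ and $R_{r'}'$ are independent if $|r-r'|>k$. Hence
$$\Big\|\frac1K\sum_rR_r'\Big\|_2\ll\sqrt{k/K}\,\beta_n=k^{-1/2}\beta_n.$$
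The $L_r$ are treated symmetrically, and (13) follows.

5. *The main term.* Put $\omega_n:=\omega_n^++\omega_n^-$ from now on, and
$$e_n:=\sum_\pm(m_{N'}^\pm-m_n^\pm)+k^{-1/2}(\omega_n+\omega_{N'}+\beta_n+\beta_{kn})+Dn^{-2/3}.$$
By (11)–(13), $\|(\pm H)_+\|_2\ll e_n$ for both signs, so $\|H\|_2\ll e_n$. Now (12) bounds the negative part of $M_J^\pm-m_n^\pm$, and (11) bounds its positive part. So also $\omega_N\ll e_n$.

If $N/2<i\le N$ and $N\le j-i<2N$, then $I_1,\dots,I_{K/4}$ lie strictly between $i$ and $j$. So $u_{ij}$ has coefficient at least $1/4$ in $H$. With $\alpha_N:=(N\sum_{N\le t<2N}v_t)^{1/2}$, orthogonality gives $\|H\|_2^2\ge\alpha_N^2/32$. Therefore
$$\alpha_N+\omega_N\ll e_n. \tag{14}$$

6. *Summation.* Fix $n_1$, let all sums run over dyadic $n\le n_1$, and put $\Sigma:=\sum(\beta_n+\omega_n)$.

Each of $\alpha_n,\beta_n,\omega_n,m_n^\pm$ is $O(D)$. So replacing the index $n$ by $kn$, $N$ or $N'$ changes its sum by $O(D\log k)$. In particular $\sum(m^\pm_{N'}-m^\pm_n)\ll D\log k$. Also $\beta_n\le\alpha_n+\beta_{2n}/\sqrt2$, whence $\sum\beta_n\ll\sum\alpha_n+D$. Summing (14), we obtain
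$$\Sigma\le c_0\big(k^{-1/2}\Sigma+D\log k\big)$$
with an absolute constant $c_0$. Fix a dyadic $k\ge\max\{2,4c_0^2\}$, and let $n_1\to\infty$. ∎

## 5. Proof of the $\zeta_1$ Theorem 3.3

As in the theorem of Zolotarev used by Mattner (2022, Theorem 3.1), we control $\zeta_1$ with the help of $\zeta_3$. Let $\sigma=1$, so that $1+D\ll\Gamma^3$. Put
$$P_n:=\mathcal L(S_n),\qquad\nu_n:=P_n-\mathrm N_{s_n},\qquad n':=\lfloor n/2\rfloor,\qquad n'':=\lceil n/2\rceil.$$

**Lemma 5.1.** $\zeta_3(\nu_n)\ll\Gamma^3n$.

*Proof.* 1. By Lemma 3.1, $(S_n)$ is a martingale whose increments have $L^3$ norm at most $\|S_1\|_3+4D\ll\Gamma$. Burkholder's inequality gives $\|S_n\|_3\ll\Gamma\sqrt n$. In particular, the claim holds for $n=1$.

For $n\ge2$, put $I:=\,]-n',n'']$, $U:=S(]-n',0])$, $V:=S(]0,n''])$ and $\Psi:=\Psi_I(0)$. Let $G$ be an independent centred normal variable with variance $\mathbb E\Psi^2$. Then $U+V+\Psi$ has law $P_n$, and has the same first two moments as $U+V+G$. To bound their $\zeta_3$ distance, we may thus take $\varphi''$ 1-Lipschitz with $\varphi''(0)=0$. Taylor's formula and Hölder's inequality give
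$$\mathbb E\varphi(U+V+\Psi)-\mathbb E\varphi(U+V+G)=\mathbb E[\varphi'(U+V)\Psi]+O(\Gamma^3\sqrt n). \tag{15}$$

2. Write $\Psi=\sum\xi_l$ over dyadic $l\le n$, where $\xi_1:=u_{01}$ and
$$\xi_l:=(\mathbb E_{]-l,l]}-\mathbb E_{]-l/2,l/2]})\Psi\qquad\text{for }l\ge2.$$
The terms of $\xi_l$ have $-l<i\le0$ and $j-i>l/2$. So $\|\xi_1\|_2\le\beta_1$, and $\|\xi_l\|_2\le\sqrt2\,\beta_{l/2}$ for $l\ge2$.

Put $U_l:=S(]-n',-l])$ and $V_l:=S(]l,n''])$. The variable $\xi_l$ depends only on the letters in $]-l,l]$, and has conditional mean zero given either half-line. It is therefore orthogonal to functions of $(U_l,V,V_l)$ and to functions of $(U,V_l)$. Hence
$$\mathbb E[\varphi'(U+V)\xi_l]=\mathbb E\big[\big(\varphi'(U+V)-\varphi'(U_l+V)-\varphi'(U+V_l)+\varphi'(U_l+V_l)\big)\xi_l\big].$$
The inner bracket is at most $|U-U_l|\,|V-V_l|$ in modulus. These two factors are independent, and each has second moment at most $l$. So the last expectation is at most $l\|\xi_l\|_2$ in modulus.

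3. Since $s_n^2=s_{n'}^2+s_{n''}^2+\mathbb E\Psi^2$, we obtain from (1) and (15)
$$\zeta_3(\nu_n)\le\zeta_3(\nu_{n'})+\zeta_3(\nu_{n''})+O\Big(\Gamma^3\sqrt n+\sum_{l\le n\text{ dyadic}}l\beta_l\Big).$$
Thus $y_j:=\max_{n\le2^j}\zeta_3(\nu_n)/n$ satisfies
$$y_j\le y_{j-1}+O\Big(\Gamma^32^{-j/2}+\sum_{i\le j}2^{i-j}\beta_{2^i}\Big).$$
By Theorem 3.2, these increments sum to $O(\Gamma^3+D)$. ∎

*Proof of Theorem 3.3.* 1. For $n\ge2$ we have $\nu_n=\nu_{n'}*\nu_{n''}+\varrho_n$, where
$$\varrho_n:=(P_n-P_{n'}*P_{n''})+\nu_{n'}*\mathrm N_{s_{n''}}+\mathrm N_{s_{n'}}*\nu_{n''}+(\mathrm N_{s_{n'}}*\mathrm N_{s_{n''}}-\mathrm N_{s_n}).$$
The first and last terms have $\zeta_1$ norm at most $\|\Psi\|_2\le4D$. If $n'\ge32D^2$, then $s_{n'}^2,s_{n''}^2\gg n$ by (8), and the middle terms have $\zeta_1$ norm $O(\Gamma^3)$ by (1) and Lemma 5.1. Otherwise their norm is $O(D)$, since $\zeta_1(\nu_m)\le2\sqrt m$. So, with an absolute $c_1$,
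$$\zeta_1(\nu_1)\le c_1\Gamma^3,\qquad\zeta_1(\varrho_n)\le c_1\Gamma^3. \tag{16}$$

2. For the quadratic term we use a restriction norm familiar from harmonic analysis. For $h>0$, put
$$\|\nu\|_{(h)}:=\inf\big\{\|\nu'\|_{\mathrm{TV}}:\widehat{\nu'}=\widehat\nu\text{ on }\{t\in\mathbb R:|t|\le1/h\}\big\}.$$
This is subadditive, and submultiplicative under convolution.

Fix a real Schwartz function $\psi$ with $\widehat\psi(t)=1$ for $|t|\le1$ and $\widehat\psi(t)=0$ for $|t|\ge2$. Let $c_2\ge1$ bound $\int|\psi|$, $\int|\psi'|$ and $\int|x\psi(x)|\,\mathrm dx$, and put $\psi_h:=\psi(\cdot/h)/h$. For $\nu$ of mass zero with $\zeta_1(\nu)<\infty$,
$$\|\nu\|_{(h)}\le\|\nu*\psi_h\|_1=\|F_\nu*\psi_h'\|_1\le c_2\zeta_1(\nu)/h. \tag{17}$$
Next write $\delta_0=\psi_{2h}+(\delta_0-\psi_{2h})$. The product $\nu_{n''}*\psi_{2h}$ depends only on $\widehat{\nu_{n''}}(t)$ for $|t|\le1/h$, and $\zeta_1(\delta_0-\psi_{2h})\le2c_2h$. By (1),
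$$\zeta_1(\nu_{n'}*\nu_{n''})\le c_2\,\zeta_1(\nu_{n'})\,\|\nu_{n''}\|_{(h)}+8c_2h. \tag{18}$$

3. Take $h:=4c_1c_2^2\Gamma^3$ and $\eta:=1/(4c_2)\le1/4$. By (16) and (17),
$$\|\nu_1\|_{(h)}\le\eta,\qquad\|\nu_n\|_{(h)}\le\|\nu_{n'}\|_{(h)}\|\nu_{n''}\|_{(h)}+\eta .$$
Induction gives $\|\nu_n\|_{(h)}\le2\eta$ for all $n$. Now (16) and (18) give
$$\zeta_1(\nu_n)\le\tfrac12\zeta_1(\nu_{n'})+O(\Gamma^3),$$
and a second induction gives $\zeta_1(\nu_n)\ll\Gamma^3$.

Finally, replacing $S_n$ by $Q_n-n\lambda$ costs at most $5D$, by Lemma 3.1(b) and (9). Replacing $s_n$ by $\sqrt n$ costs at most $4D$, by (8). ∎

## 6. Proof of the auxiliary Lemma 3.1

*Proof.* 1. Let $I=\,]a,b]\subseteq\,]A,B]$. By (2), $Q(A,B)$ differs from $Q(A,a)+Q(a,b)+Q(b,B)$ by at most $\Theta_a+\Theta_b$. The two outer terms are independent of the letters in $I$. Hence
$$\big\|\mathbb E_IQ(A,B)-\mathbb EQ(A,B)-\big(Q(a,b)-\mathbb EQ(a,b)\big)\big\|_3\le4D. \tag{19}$$

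Let $F_N$ be the average of $Q(A,B)-\mathbb EQ(A,B)$ over the $N^2$ pairs with $-A,B\in\,]N,2N]$. By (19) and a diagonal argument, along a subsequence, $\mathbb E_IF_N$ converges weakly in $L^3$ for every finite interval $I$. Call the limit $S(I)$.

Then $S(\emptyset)=0$, $\mathbb E_JS(I)=S(I\cap J)$ for all intervals $J$, and (b) holds. The averages $F_N$ and $F_N\circ\tau$ differ in only $O(N)$ of their summands, so (19) also gives $S(I+1)=S(I)\circ\tau$.

2. Put
$$u_{ij}:=S([i,j])-S([i+1,j])-S([i,j-1])+S([i+1,j-1]).$$
By telescoping, $S(I)$ is the sum stated in the lemma. Part (a) follows from step 1, since the four terms of $\mathbb E_Ju_{ij}$ cancel in pairs if $i\notin J$ or $j\notin J$.

3. For $a\le x\le b$, the variable $\Psi_I(x)=S(]a,b])-S(]a,x])-S(]x,b])$ is the weak limit of
$$(\mathbb E_{]a,b]}-\mathbb E_{]a,x]}-\mathbb E_{]x,b]}+\mathbb E)F_N .$$
This operator annihilates constants, $Q(A,x)$ and $Q(x,B)$. Weak limits preserve almost sure inequalities, so (2) yields
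$$|\Psi_I(x)|\le(\mathbb E_{]a,b]}+\mathbb E_{]a,x]}+\mathbb E_{]x,b]}+\mathbb E)\Theta_x=\mathbb E_I\Lambda_x,$$
where
$$\Lambda:=\Theta+\mathbb E_{]-\infty,0]}\Theta+\mathbb E_{]0,\infty[}\Theta+\mathbb E\Theta.$$
The bounds on $\Lambda$ follow from (3), as these conditional expectations are contractions commuting with $\mathbb E_{]-m,m]}$. ∎

## References

- Benoist, Y. and Quint, J.-F. (2016). Central limit theorem on hyperbolic groups. *Izv. Math.* **80**.
- Bestvina, M. and Fujiwara, K. (2009). A characterization of higher rank symmetric spaces via bounded cohomology. *Geom. Funct. Anal.* **19**.
- Björklund, M. and Hartnick, T. (2011). Biharmonic functions on groups and limit theorems for quasimorphisms along random walks. *Geom. Topol.* **15**.
- Cai, Z.-J., Shao, Q.-M., Xiao, H. and Zhang, Z.-S. (2026). Berry–Esseen bounds for products of random matrices under a $2+\delta$ polynomial moment. arXiv:2610.33342.
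- Cantrell, S. (2021). Statistical limit laws for hyperbolic groups. *Trans. Amer. Math. Soc.* **374**.
- Choi, I. (2022). Random walks and contracting elements I: Deviation inequality and limit laws. arXiv:2207.06597.
- Choi, I. (2023). Central limit theorem and geodesic tracking on hyperbolic spaces and Teichmüller spaces. *Adv. Math.* **431**.
- Dekking, F. M. and Host, B. (1991). Limit distributions for minimal displacement of branching random walks. *Probab. Theory Related Fields* **90**.
- Gouëzel, S. (2022). Exponential bounds for random walks on hyperbolic spaces without moment conditions. *Tunis. J. Math.* **4**.
- Horbez, C. (2018). Central limit theorems for mapping class groups and $\mathrm{Out}(F_N)$. *Geom. Topol.* **22**.
- Jirak, M. (2026). Optimal nonuniform Berry–Esseen bound with sharp weak dependence. arXiv:2612.00524.
- Le Page, É. (1982). Théorèmes limites pour les produits de matrices aléatoires. *Lecture Notes in Math.* **928**.
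- Mathieu, P. and Sisto, A. (2020). Deviation inequalities for random walks. *Duke Math. J.* **169**.
- Mattner, L. (2022). A convolution inequality, yielding a sharper Berry–Esseen theorem for summands Zolotarev-close to normal. arXiv:2210.04060.
- Minsky, Y. (1996). Quasi-projections in Teichmüller space. *J. Reine Angew. Math.* **473**.
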